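\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\pf}{\noindent{\sc Proof.}\ }
\newcommand{\qed}{\hfill\rule{2mm}{2mm}\par\medskip}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\C}{{\bf C}}
\newcommand{\OO}{{\cal O}}

\begin{document}

\title{\Large\bf On the squarefree parts of polynomial values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a polynomial of degree $d\geq 3$ with integer coefficients and
without multiple roots. We prove that the equation $f(n)=sy^2$ has
$O(S^{1-\kappa+\varepsilon}(\log N)^C)$ integer solutions with $y\neq0$,
$|n|\leq N$ and $s$ squarefree, $|s|\leq S$. Here
$\kappa=(1-9/2^{d+1})/(2d)$ and $C$ is an absolute constant. Consequently, in
every degree the squarefree part of $f(n)$ exceeds $n^{1+\kappa}$ for almost
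all $n$. Also, all but $O(S^{1-\kappa/2})$ of the twists $sy^2=f(x)$ have no
nontrivial integer point below $\exp(S^c)$. We do not know how to remove the
factor $(\log N)^C$.
\end{abstract}

\begingroup
\renewcommand{\thefootnote}{}
\footnotetext{{\it 2020 Mathematics Subject Classification.} Primary 11D45,
11N32; Secondary 11G30.

{\it Key words.} squarefree part, quadratic twist, integer points, determinant
method, Hilbert irreducibility}
\endgroup

\section{Introduction}

Let $f\in\Z[x]$ have degree $d\geq 3$ and no multiple roots. The squarefree
part of a nonzero integer $m$ is the squarefree integer $s(m)$ for which
$m/s(m)$ is a square. Thus $s(f(n))=s$ means that the quadratic twist
\begin{equation}\label{twist}
sy^2=f(x)
\end{equation}
has an integer point with $x=n$ and $y\neq 0$.

One expects $|s(f(n))|>n^{d-\varepsilon}$ for almost all $n$. For cubic
polynomials this follows from Hooley's work \cite{Hoo} on power-free values,
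and in general it follows from the $abc$ conjecture \cite{Gra1}.
Unconditionally, for polynomials of large degree, the square sieve shows that
$s(f(n))$ is seldom very small (see \cite{LS}), but it gives nothing for
squarefree parts larger than $n$. As far as we know, it has been open whether
for each $f$ there is a $c>0$ such that $|s(f(n))|>n^{1+c}$ for almost all $n$.

We answer this question by estimating, for $S,N\geq3$, the numbers
\begin{align*}
Q(S,N)&=\#\{n\in\Z:\ |n|\leq N,\ f(n)\neq0,\ |s(f(n))|\leq S\},\\
M(S,N)&=\#\{s(f(n)):\ |n|\leq N,\ f(n)\neq0,\ |s(f(n))|\leq S\}.
\end{align*}

The second number counts the twists (\ref{twist}) which have a nontrivial
integer point. Granville \cite{Gra2} conjectured that $M(S,\infty)$ has order
$S^{1/d}$. He also showed that the $abc$ conjecture gives
$|x|\ll|s|^{1/(d-2)+\varepsilon}$ in (\ref{twist}). If $f$ is irreducible, then
the trivial bound $O(S)$ can be improved by a power of $\log S$, because $f$
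must have a root modulo each prime factor of $s$. Chan \cite{Cha} and Browning
and Chan \cite{BC} obtained logarithmic savings for the Weierstrass models of
the twists of an elliptic curve, in one case under a weak form of the
Hall--Lang conjecture. For irreducible cubics and $N$ close to $S$, the method
of Reuss \cite{Reu2} saves a power of $S$.

We save a power of $S$ for every $f$, and we allow $N$ to be exponentially
large. Put
\[ \kappa=\frac1{2d}\Big(1-\frac{9}{2^{d+1}}\Big), \]
so that $\kappa=7/96$ for $d=3$ and $\kappa=23/256$ for $d=4$. Implied
constants may depend on $f$ and $\varepsilon$. By a descent, followed by the
determinant method and an effective form of Hilbert's irreducibility theorem,
we prove

\begin{theorem}\label{tm:1}
There is an absolute constant $C$ such that, for all $\varepsilon>0$ and
$S,N\geq 3$,
\[ M(S,N)\leq Q(S,N)\ll S^{1-\kappa+\varepsilon}(\log N)^C. \]
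\end{theorem}

The choice $S=N^{1+\kappa}$ answers the question above.

\begin{theorem}\label{tm:2}
$|s(f(n))|>n^{1+\kappa}$ for all but $O(N^{1-\kappa^2+\varepsilon})$ positive
integers $n\leq N$.
\end{theorem}

A comparison with the contribution of the small primes then gives

\begin{theorem}\label{tm:3}
If $f$ is irreducible, then for at least $(\kappa-o(1))N$ positive integers
$n\leq N$ some prime $p>N$ divides $f(n)$ to an odd power.
\end{theorem}

Taking $N$ very large instead, we obtain

\begin{theorem}\label{tm:4}
There is a constant $c=c(d)>0$ such that, for all but $O(S^{1-\kappa/2})$
squarefree integers $s$ with $|s|\leq S$, the curve (\ref{twist}) has no
integer point with $y\neq 0$ and $|x|\leq\exp(S^c)$.
\end{theorem}

\section{Descent}

If $a$ is the leading coefficient of $f$, then $g(x)=a^{d-1}f(x/a)$ is monic
and $|s(g(an))|\leq|a|\,|s(f(n))|$. So in proving Theorem \ref{tm:1} we may
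assume that $f$ is monic. Let $\alpha_1,\ldots,\alpha_d\in\C$ be its roots, and
write
\[ K=\Q[x]/(f)=K_1\times\cdots\times K_r, \]
where $K_j$ is a number field of degree $d_j$. Let $\theta\in K$ be the class
of $x$, and let $\OO$ be the product of the rings of integers of the $K_j$.
For $\beta\in K$ we denote by $\beta_i$ the image of $\beta$ under the
homomorphism $\theta\mapsto\alpha_i$. Let $I_j$ be the set of those $i$ for
which this homomorphism factors through $K_j$.

\begin{lemma}\label{l:1}
There is a constant $c_1=c_1(f)\geq1$ with the following property. If
$f(n)\neq0$, then there are $\sigma,\eta\in\OO$ and powers of two
$B_1,\ldots,B_r\geq 1$ such that
\begin{gather}
\sigma(n-\theta)=\eta^2, \label{desc}\\
c_1^{-1}B_j\leq|\sigma_i|\leq c_1B_j\qquad(i\in I_j,\ 1\leq j\leq r),
\label{size}
\end{gather}
and $\prod_jB_j^{d_j}\ll|s(f(n))|$. Moreover,
$s(f(n))=s(\sigma_1\cdots\sigma_d)$.
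\end{lemma}

\pf
In $K_j$ write $(n-\theta)=\mathfrak a_j\mathfrak b_j^2$, where the ideal
$\mathfrak a_j$ is squarefree. Let $p$ be a prime which divides $f(n)$ but not
the discriminant of $f$. Then $n$ is a simple root of $f$ modulo $p$. Hence,
among all prime ideals above $p$ in all the $K_j$, exactly one divides
$n-\theta$. It has norm $p$, and its exponent is the exponent of $p$ in $f(n)$.
Therefore $\prod_j{\rm N}\mathfrak a_j\ll|s(f(n))|$.

Choose an integral ideal $\mathfrak c_j$ of bounded norm in the class of
$\mathfrak b_j$. Let $\gamma\in K$ have as its $j$th component a generator of
$\mathfrak c_j\mathfrak b_j^{-1}$, and put $\sigma=(n-\theta)\gamma^2$,
$\eta=(n-\theta)\gamma$. The $j$th component of $\sigma$ generates
$\mathfrak a_j\mathfrak c_j^2$. Thus $\sigma\in\OO$, (\ref{desc}) holds, and
so $\eta\in\OO$.

By Dirichlet's unit theorem we can multiply $\gamma$ by a unit so that
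$|\sigma_i|\asymp({\rm N}\mathfrak a_j)^{1/d_j}$ for $i\in I_j$. This gives
(\ref{size}) and the bound for $\prod B_j^{d_j}$. The last assertion follows
by taking norms in (\ref{desc}).
\qed

Since $\sigma$ determines $s(f(n))$, we will count the elements $\sigma$. Fix
$B_1,\ldots,B_r$ and a number $X$. We call $\sigma\in\OO$ {\em admissible} if
it satisfies (\ref{size}), and (\ref{desc}) holds for some $\eta\in\OO$ and
some integer $n$ with $X\leq|n|<2X$, $f(n)\neq0$. Number the fields so that
$B_1$ is the largest of the $B_j$, and put
\[ B=B_1,\qquad V=\prod_jB_j^{d_j},\qquad k=2^{d-1},\qquad
\delta=\frac{9}{4k}+\varepsilon,\qquad R=B^{1-\delta}. \]
Since $k\geq4$, we may assume that $\delta<1$.

Let $\omega=(1,0,\ldots,0)\in\OO$. Then $\omega_i=1$ for $i\in I_1$, and
$\omega_i=0$ otherwise. By a {\em segment} we mean a set
\[ \{\tau+u\omega:\ u\in\Z,\ 0\leq u\leq R\} \]
whose initial element $\tau$ is admissible.

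\begin{lemma}\label{l:2}
The admissible elements can be covered by $O(V/R)$ segments.
\end{lemma}

\pf
In each coset of $\Z\omega$, repeatedly start a segment at the first
admissible element not yet covered. The resulting segments are disjoint, and
each has more than $R$ elements. All these elements satisfy
$|\sigma_i|\ll B_j$ for $i\in I_j$, and $\OO$ has only $O(V)$ such elements.
\qed

\section{An auxiliary equation}

Fix a segment with initial element $\tau$. A {\em solution} on this segment is
a triple $(u,n,\eta)\in\Z\times\Z\times\OO$ such that $0\leq u\leq R$,
$X\leq|n|<2X$, $f(n)\neq0$ and $(\tau+u\omega)(n-\theta)=\eta^2$. It gives the
point $(u,n,\eta_1,\ldots,\eta_d)$ on the surface
\begin{equation}\label{surf}
Y_i^2=(\tau_i+\omega_iu)(x-\alpha_i)\qquad(1\leq i\leq d).
\end{equation}
We will show that these points lie on a few curves. We need an estimate of the
kind used by Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB1,HB2}. We
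include the proof, since the size of our determinants is unbounded.

\begin{lemma}\label{l:3}
Let $\varphi_1,\ldots,\varphi_J$ be holomorphic and bounded by $A$ on the
bidisc $|w|,|\xi|\leq\rho$. Let $\lambda,\mu>0$, and let
$|w_m|\leq\frac12\rho e^{-\lambda}$, $|\xi_m|\leq\frac12\rho e^{-\mu}$ for
$1\leq m\leq J$. Then
\[ \frac1J\log\big|\det\big(\varphi_l(w_m,\xi_m)\big)\big|\leq
-\frac23\sqrt{2\lambda\mu J}+\lambda+\mu+\log(4AJ). \]
\end{lemma}

\pf
The coefficient of $w^i\xi^j$ in $\varphi_l$ is at most $A\rho^{-i-j}$ in
absolute value. Expand the determinant by choosing one monomial
$w^{i_l}\xi^{j_l}$ from each $\varphi_l$. A term vanishes unless these
monomials are distinct, and it is always bounded by
\[ J!\,A^J\prod_l2^{-i_l-j_l}e^{-i_l\lambda-j_l\mu}. \]
The products $\prod_l2^{-i_l-j_l}$ have sum at most $4^J$.

Comparing areas, we see that at most $(t+\lambda+\mu)^2/(2\lambda\mu)$ pairs
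of nonnegative integers satisfy $i\lambda+j\mu\leq t$. So the $l$th smallest
value of $i\lambda+j\mu$ is at least $\sqrt{2\lambda\mu l}-\lambda-\mu$. Since
$\sum_{l\leq J}\sqrt l\geq\frac23J^{3/2}$, the lemma follows.
\qed

From now on $T$ runs over the $k$ subsets of $\{1,\ldots,d\}$ of even
cardinality. We write $Y_T=\prod_{i\in T}Y_i$ and
$\eta_T=\prod_{i\in T}\eta_i$.

\begin{lemma}\label{l:4}
Assume that $X\geq B^{1/3}$ and that $B$ is large in terms of $f$ and
$\varepsilon$. Then there are at most $2^k$ nonzero polynomials
\[ G=\sum_TG_T(u,x)\,Y_T,\qquad G_T\in\C[u,x],\quad \deg_uG_T\ll\log X,\quad
\deg_xG_T\ll1, \]
such that each solution on the segment is a zero of one of them.
\end{lemma}

\pf
Choose $0<\rho\leq1$, depending only on $f$, such that $c_1\rho\leq\frac12$
and $|\alpha_i|\rho\leq\frac12$ for all $i$. By (\ref{size}), the functions
\[ \psi_T(w,\xi)=\prod_{i\in T}\Big(1+\frac{\omega_iBw}{\tau_i}\Big)^{1/2}
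(1-\alpha_i\xi)^{1/2} \]
are holomorphic and bounded by $2^d$ for $|w|,|\xi|\leq\rho$. Fix a square
root $C_T$ of $\prod_{i\in T}\tau_i$; then $C_T\ll B^{d/2}$. Comparing
squares, we find that every solution satisfies
\begin{equation}\label{sign}
\eta_T=\pm\,C_T\,n^{|T|/2}\,\psi_T(u/B,1/n)
\end{equation}
for all $T$. Divide the solutions into at most $2^k$ classes according to the
signs in (\ref{sign}). We construct one polynomial for each class.

Let $b_0$ be a large integer, to be fixed below, and put
\[ a_0=\Big\lceil\frac{2b_0\log X}{\log B}\Big\rceil,\qquad J=ka_0b_0. \]
Take any $J$ solutions from one class. Let $\Delta$ be the determinant whose
rows correspond to these solutions and whose columns are
\[ u^an^b\eta_T\qquad(0\leq a<a_0,\ \ 0\leq b<b_0,\ \ |T|\mbox{ even}). \]
The entries are algebraic integers in the splitting field of $f$. An
automorphism of this field permutes the indices $i$, so it only permutes the
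columns. Hence $\Delta^2\in\Z$.

With $w=u/B$ and $\xi=1/n$, formula (\ref{sign}) gives
\[ u^an^b\eta_T=\pm\,C_TB^a\cdot n^{b_0+d}\cdot
w^a\xi^{\,b_0+d-b-|T|/2}\,\psi_T(w,\xi), \]
where the sign depends only on the column. Take the first factor out of each
column and the second out of each row. To what remains we apply Lemma
\ref{l:3} with
\[ A=2^d,\qquad \lambda=\log(\rho B^{\delta}/2),\qquad \mu=\log(\rho X/2). \]
For fixed $b_0$ and $B\to\infty$, uniformly in $X\geq B^{1/3}$, we have
$\log J=o(\log X)$ and
\[ 2\lambda\mu J\geq(4k\delta-o(1))\,b_0^2\log^2X. \]
The mean of $a\log B$ over the columns is
$\frac12(a_0-1)\log B\leq b_0\log X$. Therefore
\[ \frac1J\log|\Delta|\leq
\Big(2b_0-\frac43\sqrt{k\delta}\,b_0+c_2+o(1)\Big)\log X, \]
where $c_2$ depends only on $f$.

Now $k\delta>9/4$, so $\frac43\sqrt{k\delta}>2$. We can thus fix
$b_0=b_0(f,\varepsilon)$ so that the right-hand side is negative for all large
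$B$. Then $|\Delta|<1$, and hence $\Delta=0$. So the matrix formed from all
solutions in the class has rank less than $J$. A linear relation between its
columns is the required polynomial.
\qed

\begin{remark}
{\rm Heath-Brown \cite{HB2} and Reuss \cite{Reu2} studied power-free values by
factoring $n-\theta$ in a number field and applying an approximate determinant
method. The constant $9/4$ arises from the same optimization as the constant
$9/8$ in \cite{Reu1}. What we add is to let $\sigma$ move only along a line,
while using all $2^{d-1}$ products $\eta_T$. The gain is then independent of
the size of $X$.}
\end{remark}

\section{Exceptional segments}

Hilbert's irreducibility theorem says nothing about a curve on (\ref{surf})
whose coordinates are rational functions of $u$. We show that such curves
exist only for very special $\tau$.

\begin{lemma}\label{l:5}
Let $x\in\C(u)$ have degree at most $D_0$, and assume that
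$(\tau_i+\omega_iu)(x-\alpha_i)$ is a nonzero square in $\C(u)$ for every $i$.
Then $f$ is irreducible, and $\tau+\Z\omega$ is contained in one of
$O(D_0^2)$ proper $\Q$-subspaces of $K$. These subspaces depend only on $f$
and $D_0$.
\end{lemma}

\pf
Taking $i\in I_1$, we see that $x$ is not constant. Let $D\geq1$ be its
degree. Let ${\cal P}$ consist of $\infty$ and the points $-\tau_i$,
$i\in I_1$. At a point outside ${\cal P}$ all the functions $x-\alpha_i$ have
even order. Hence every point of $x^{-1}(\{\alpha_1,\ldots,\alpha_d,\infty\})$
outside ${\cal P}$ has even ramification index, and this preimage has at most
$\frac12((d+1)D+|{\cal P}|)$ points. The Riemann--Hurwitz formula gives
\[ 2D-2\geq\tfrac12\big((d+1)D-|{\cal P}|\big). \]
Consequently
\[ d-3\leq(d-3)D\leq|{\cal P}|-4\leq d_1-3\leq d-3, \]
and equality holds throughout. Thus $f$ is irreducible, $\omega=1$, the
$\tau_i$ are distinct, and either $D=1$ or $d=3$.

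Let $D=1$. Each $x-\alpha_i$ has odd order at $u=\infty$, so $x$ has a pole
there and is a linear polynomial. The hypothesis now forces
$x(-\tau_i)=\alpha_i$ for all $i$. So $\tau$ lies in the span of $1$ and
$\theta$ in $K\otimes\C=\C^d$. Hence $\tau+\Z\subset\Q+\Q\theta$, which is a
proper subspace.

Let $d=3$, and put $g(u)=\prod_i(u+\tau_i)$. Then $g(u)f(x)=y^2$ with
$y\in\C(u)$. The formula $(u,v)\mapsto(x,y/v)$ defines a map of degree $D$
from the elliptic curve $v^2=g(u)$ to the elliptic curve $E:\ v^2=f(x)$. By
passing to the dual isogeny, we see that the first curve is isomorphic to the
quotient of $E$ by a subgroup of order $D$. The group $E(\C)$ has $O(D_0^2)$
subgroups of order at most $D_0$. The $j$-invariant of $v^2=g(u)$ leaves at
most six values for
\[ \ell=\frac{\tau_3-\tau_1}{\tau_2-\tau_1}. \]
For each of these $O(D_0^2)$ values of $\ell$, the elements $\beta\in K$ with
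$\beta_3-\beta_1=\ell(\beta_2-\beta_1)$ form a $\Q$-subspace. It is proper
because $K$ spans $\C^3$. One of these subspaces contains $\tau+\Z$.
\qed

\section{Ordinary segments}

We will use two known results. The first is an effective form of Hilbert's
irreducibility theorem, due to Walkowiak.

\begin{theorem}[\cite{Wal}]\label{tm:W}
There is an absolute constant $c_3$ with the following property. Let
$F\in\Z[u,Z]$ be irreducible, with $\deg_uF\leq m$ and $\deg_ZF=\nu\geq2$. Let
its coefficients be at most $H$ in absolute value, where $m\geq 1$ and
$H\geq16$. Then, for $R\geq3$, the number of positive integers $u\leq R$ for
which $F(u,Z)$ is reducible over $\Q$ is
\[ O_{\nu}\big((m\log H\log R)^{c_3}R^{1/2}\big). \]
\end{theorem}

The second is a special case of a theorem of Evertse and Silverman.

\begin{theorem}[\cite{ES}]\label{tm:ES}
Let $g\in\Z[x]$ have no multiple roots, and let the number field $L$ contain
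three of its roots. Let $\Sigma$ be the set of primes which divide the
discriminant or the leading coefficient of $g$. Then $g(n)$ is a nonzero
square for at most $c(L)^{1+|\Sigma|}$ integers $n$, where $c(L)$ depends only
on $L$.
\end{theorem}

\begin{lemma}\label{l:6}
Under the assumptions of Lemma \ref{l:4}, the number of admissible elements is
$O(VR^{-1/2}(\log X)^{c_4})$, where $c_4$ is an absolute constant.
\end{lemma}

\pf
Fix a segment and one of the polynomials $G$ from Lemma \ref{l:4}. The
right-hand sides in (\ref{surf}) are independent modulo squares, since
$x-\alpha_i$ occurs only in the $i$th of them. Hence the surface (\ref{surf})
is irreducible, and on it the $Y_T$ are linearly independent over $\C[u,x]$.
So $G$ cuts out a set ${\cal Z}$ of dimension at most one. By B\'ezout's
theorem, the degrees of its irreducible components have sum $O(\log X)$.

The same argument applies to the curve obtained from (\ref{surf}) by fixing
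$u$, for all but finitely many values of $u$. On such a curve $G$ has bounded
degree. Therefore ${\cal Z}$ has $O(1)$ points over a general value of $u$.

Fix a $\Z$-basis of $\OO$. By a linear change of variables, replace
$Y_1,\ldots,Y_d$ by the coordinates $z_1,\ldots,z_d$ with respect to this
basis. Since $B\leq X^3$, the solutions become integer points whose
coordinates are $X^{O(1)}$. Let $\Gamma$ be a component of ${\cal Z}$ which
contains a solution. If $u$ is constant on $\Gamma$, then $\Gamma$ accounts
for one element of the segment. Otherwise there are two cases.

Suppose first that one of the functions $x,z_1,\ldots,z_d$ on $\Gamma$ is not
in $\C(u)$, and call it $z$. Then $F(u,z)=0$ on $\Gamma$ for an irreducible
$F\in\C[u,Z]$ of total degree $m\ll\log X$, with $2\leq\deg_ZF\ll1$. We may
assume that the solutions on $\Gamma$ give more than $m^2$ values of $u$. By
B\'ezout's theorem, $F$ is then, up to a scalar, the only polynomial of degree
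at most $m$ which vanishes at the corresponding points $(u,z)$. This condition
is a linear system in $O(m^2)$ unknowns, with integer coefficients of size
$X^{O(m)}$. By Cramer's rule we may take $F$ primitive in $\Z[u,Z]$, with
$\log H\ll m^3\log X$.

At a solution, $F(u,Z)$ has an integer root. So it is reducible over $\Q$,
unless $u$ is one of the at most $m$ values at which its degree drops. By
Theorem \ref{tm:W}, the component $\Gamma$ accounts for
$O(R^{1/2}(\log X)^{6c_3+2})$ elements of the segment. Now sum over the
$O(\log X)$ components, the polynomials $G$, and the $O(V/R)$ segments of
Lemma \ref{l:2}. The total is within the required bound.

Suppose now that $x,z_1,\ldots,z_d$ all lie in $\C(u)$. The degree of $x$ is
at most $\deg\Gamma\ll\log X$. No function $x-\alpha_i$ vanishes identically,
because $\Gamma$ contains a solution. So Lemma \ref{l:5} applies. It shows that
$V=B^d$, and that the whole segment lies in one of $O(\log^2X)$ fixed proper
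subspaces of $K$. A proper subspace contains $O(B^{d-1})$ elements of $\OO$
which satisfy (\ref{size}). Hence all segments of this kind together contain
$O(VB^{-1}\log^2X)$ admissible elements.
\qed

\noindent{\sc Proof of Theorem \ref{tm:1}.}\
Apply Theorem \ref{tm:ES} to $g=sf$ and the splitting field of $f$. It shows
that a given $s$ with $|s|\leq S$ equals $s(f(n))$ for $O(S^{\varepsilon})$
integers $n$. So it is enough to estimate $M(S,N)$, and we may assume that $S$
is large.

The integers with $|n|<2S^{1/2}$ give $O(S^{1/2})$ values. Every other $n$
satisfies $X\leq|n|<2X$ for a power of two $X$ with $S^{1/2}\leq X\leq N$. By
Lemma \ref{l:1}, the value $s(f(n))$ is determined by an element which is
admissible for this $X$ and for some $B_1,\ldots,B_r$ with $V\ll S$. There are
$O((\log S)^d\log N)$ choices of these parameters.

If $B<S^{1/(2d)}$, then there are $O(V)=O(S^{1/2})$ admissible elements.
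Otherwise $B$ is large, and $B\ll S$ gives $X\geq B^{1/3}$, so Lemma \ref{l:6}
applies. Since $B\geq V^{1/d}$, we have
\[ VR^{-1/2}\leq V^{1-(1-\delta)/(2d)}\ll S^{1-\kappa+\varepsilon}. \]
As $\kappa<1/2$ and $\varepsilon$ is arbitrary, the theorem follows.
\qed

\noindent{\sc Proof of Theorem \ref{tm:2}.}\
Apart from the zeros of $f$, there are at most $Q(N^{1+\kappa},N)$ exceptions,
and $(1+\kappa)(1-\kappa)=1-\kappa^2$.
\qed

\noindent{\sc Proof of Theorem \ref{tm:3}.}\
Let $\nu(p)$ be the number of roots of $f$ modulo $p$. Since $f$ is
irreducible, the prime ideal theorem gives
\begin{equation}\label{cheb}
\sum_{n\leq N}\ \sum_{p\leq N,\ p\mid f(n)}\log p
=\sum_{p\leq N}\nu(p)\Big(\frac Np+O(1)\Big)\log p=(1+o(1))N\log N.
\end{equation}
Let $W$ be the number of $n\leq N$ for which $s(f(n))$ has no prime factor
greater than $N$. For such $n$, the inner sum on the left of (\ref{cheb}) is
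at least $\log|s(f(n))|$. Fix $1<t<1/(1-\kappa)$. By Theorem \ref{tm:1},
$|s(f(n))|>N^t$ for all but $o(N)$ integers $n\leq N$. Hence
$tW\leq(1+o(1))N$. Letting $t$ tend to $1/(1-\kappa)$, we get
$W\leq(1-\kappa+o(1))N$.
\qed

\noindent{\sc Proof of Theorem \ref{tm:4}.}\
In Theorem \ref{tm:1} take $\varepsilon=\kappa/4$ and $N=\exp(S^c)$, with
$c=\kappa/(4C)$.
\qed

\section{Concluding remarks}

Theorem \ref{tm:4} falls short of a power saving for $M(S,\infty)$. Linear
forms in logarithms show that the integer points on (\ref{twist}) satisfy
$\log|x|\ll|s|^{c'}$ for some $c'=c'(f)$ (see \cite{BEG}). This has the same
shape as our range, but $c'$ is much larger than $c$. A bound
$\log|x|\ll|s|^{\varepsilon}$ for every $\varepsilon>0$ would give
$M(S,\infty)\ll S^{1-\kappa+\varepsilon}$ by Theorem \ref{tm:1}. Such a bound
is far weaker than the polynomial bounds for $|x|$ predicted by the Hall--Lang
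and $abc$ conjectures.

The exponent $1-\kappa$ is far from the conjectured value $1/d$. The element
$\sigma$ has $d$ coordinates and we gain in only one of them, which is why
$\kappa$ is about $1/(2d)$.

Finally, Lemma \ref{l:4} is useful only when $2^{d-1}>9/4$, and this just
fails for $d=2$. For $f(x)=x^2-1$, the analogue of Theorem \ref{tm:4} would
say that the fundamental solution of the Pell equation $x^2-sy^2=1$ exceeds
$\exp(s^c)$ for almost all squarefree $s$. Our argument does not give this.

\end{document}
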